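\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\title{Lazy block interior point method for linear and conic programming in matrix multiplication time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study linear minimization over the intersection of an affine subspace of $\R^N$ with a product of cones of bounded dimension, each equipped with a self-concordant barrier. This class contains linear programming, as well as the regularized empirical risk models that motivate block Newton methods for composite self-concordant minimization. We propose a lazy block interior point (LBIP) method. It reduces its bound on the duality gap by a constant factor using one Newton matrix and $O(N\log^2N)$ single-block updates, regardless of conditioning. Consequently, for every matrix multiplication exponent $\omega\ge2$, the problem can be solved deterministically to accuracy $\epsilon$ in $O((N^\omega+N^2\log^2N)\log(N/\epsilon))$ arithmetic operations. The best earlier bound for linear programming that we know of is randomized and contains the further terms $N^{2.5-\alpha/2}$ and $N^{2+1/18}$, where $\alpha$ is the dual exponent of matrix multiplication. If $\omega>2$ and $\epsilon=N^{-O(1)}$, our bound improves to $O(N^\omega)$, the cost of a constant number of matrix inversions. For problems with $d$ coupling equations, a randomized implementation takes $O((Nd^{\omega-1}+Nd\log^4N)\log(N/\epsilon))$ expected operations. Up to logarithmic factors, this is the standard cost of a single Newton step.
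\end{abstract}

\section{Introduction}

This paper concerns the arithmetic cost of solving
\beq\label{prob}
F^*=\min_x\left\{\ip{c}{x}:\ Ax=b,\ x\in K:=K_1\times\cdots\times K_n\right\},
\eeq
where $x\in\R^N$ and each $K_i$ is a convex cone of bounded dimension with a self-concordant barrier $f_i$. Linear programming (LP) is the case $K_i=\R_+$.

Problem \eqref{prob} also covers composite models of the form
\beq\label{erm}
\min_\xi\ \frac1m\sum_{i=1}^m\phi_i(\ip{a^i}{\xi})+\frac\lambda2\|\xi\|^2+\sum_jg_j(\xi_j),
\eeq
whenever computable barriers are available for the conic hulls of the epigraphs of $\phi_i$ and $g_j$. The squared, logistic and hinge losses and the $\ell_1$ regularizer are examples.

Models such as \eqref{erm} are a main application of composite self-concordant minimization \cite{TrKyCe15,ZhXi15}. The proximal damped Newton method of Tran-Dinh et al.\ \cite{TrKyCe15} has an affine-invariant iteration bound, but each iteration involves the whole Hessian. To avoid this expense, Lu \cite{Lu16} proposed a randomized block version and tested it on regularized logistic regression. Its iterations are cheap, but its rate of convergence depends on the conditioning of the Hessian. This leaves a basic question: can block updates lower the \emph{total} cost of a Newton-type method to about that of one Newton step, without bringing in a condition number?

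For LP the question has a long history. Path-following methods take $O(\sqrt N\log(N/\epsilon))$ Newton steps \cite{Re88,NeNe94}; see \cite{DvNe24} for an extension to general self-concordant functions. Karmarkar \cite{Ka84} and Vaidya \cite{Va89} reduced the average cost of a step by low-rank updates of the Newton matrix. Cohen, Lee and Song \cite{CoLeSo21} obtained the randomized bound
\beq\label{cls}
\left(N^\omega+N^{2.5-\alpha/2}+N^{2+1/6}\right)N^{o(1)}\log(1/\epsilon),
\eeq
where $\omega$ and $\alpha$ are the exponent and the dual exponent of matrix multiplication. Van den Brand \cite{Br20} derandomized it, and Lee, Song and Zhang \cite{LeSoZh19} extended it to convex blocks of bounded dimension. Jiang et al.\ \cite{JiSoWeZh21} replaced $1/6$ by $1/18$ with a randomized method. For $\omega$ near $2.372$ \cite{Al25} the first term in \eqref{cls} dominates. Because of the other two terms, however, these results do not show that LP is as easy as matrix multiplication. For example, if $\omega=2$ they give only the exponent $2+1/18$. For LPs with $d$ equations, van den Brand et al.\ \cite{BrLe21} obtained the randomized bound $Nd+d^{2.5}$, up to logarithmic factors.

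We propose a lazy block interior point (LBIP) method for \eqref{prob}. It consists of $O(\log(N/\epsilon))$ phases. During a phase the Newton matrix is fixed, and the method makes $O(N\log^2N)$ block updates. Each update solves a problem of bounded dimension by Newton steps and reads one block column of a projection matrix. Let $\omega\in[2,3]$ be any number such that $N\times N$ matrices can be multiplied in $O(N^\omega)$ operations, and let $d\le N$ be the number of equations that couple different blocks. We prove the following bounds on the total number of operations (Theorem \ref{thm:main}):
\begin{align}
&O\big((N^2d^{\omega-2}+N^2\log^2N)\log(N/\epsilon)\big)&&\text{deterministically};\label{b1}\\
&O\big(N^\omega(1+\log(1/\epsilon)/\log N)\big)&&\text{deterministically, if }\omega>2;\label{b2}\\
&O\big((Nd^{\omega-1}+Nd\log^4N)\log(N/\epsilon)\big)&&\text{in expectation}.\label{b3}
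\end{align}
Bound \eqref{b1} removes both extra terms from \eqref{cls}. As far as we know, it is the first to place LP in matrix multiplication time whatever the value of $\omega$. Bound \eqref{b2} also removes all logarithmic factors at inverse polynomial accuracy. A smaller exponent there would give a faster algorithm for dense linear systems with polynomial condition number, since these are a special case. Bound \eqref{b3} answers the question above for \eqref{prob}, because $O(Nd^{\omega-1})$ is the standard cost of forming and solving one Newton system. For LP it improves polynomially on both $N^\omega$ and $Nd+d^{2.5}$ when $N=d^{\beta}$ with $1<\beta<3.5-\omega$. For larger $N$ and $\omega>2$, the bound of \cite{BrLe21} remains better.

Like \eqref{cls}, our bounds count operations on real numbers, and we make no claim about bit complexity. They do not cover large semidefinite blocks, such as the graphical model discussed in \cite{Lu16}.

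Several ingredients come from earlier work. Rescaling methods \cite{Ch15,PeSo17} also alternate between computing a projection and running a first-order procedure, but they typically need on the order of $N$ rescalings per bit of accuracy. Our invariant is a conic form of the wide neighborhood of \cite{MiToYe93}. Our inner iteration is a mirror descent variant of Spingarn's method of partial inverses \cite{Sp83}. The hyperbolic cosine potential, the dyadic rule for lazy updates and the tree of sketches have all been used in short-step methods \cite{CoLeSo21,LeVe21,DoLeYe21}. The coordinate methods for matrix games in \cite{CaJiSiTi20} suggested that about $N^2$ operations per projection could suffice. The new point is that a whole long step can be made with a fixed projection and nearly linearly many block updates. The reason is that the squared residual in inequality \eqref{key} below both absorbs the error due to outdated blocks and bounds the number of updates.

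Subsection \ref{sec:not} fixes the assumption and notation. Section \ref{sec:alg} describes LBIP, and Section \ref{sec:tech} contains some lemmas. Convergence and complexity are established in Section \ref{sec:conv}. Section \ref{sec:app} treats LP and regularized logistic regression.

\subsection{Assumption, notation and facts}\label{sec:not}

For $y\in\R^N$, the subvector belonging to $K_i$ is $y_i\in\R^{N_i}$. We write $\|\cdot\|$ for the Euclidean norm and set
\[
\|y\|_1=\sum_i\|y_i\|,\qquad\|y\|_\infty=\max_i\|y_i\|.
\]
Let $K^*$ be the dual cone of $K$, let $L=\ker A$, and let $f(x)=\sum_if_i(x_i)$. The local norm at $w$ is $\|h\|_w=\ip{h}{\nabla^2f(w)h}^{1/2}$, and $\|\cdot\|_w^*$ is its dual. The same symbols are used within a single block.

\begin{assumption}\label{ass}
\begin{itemize}
\item[(i)] Each $K_i$ is a closed convex pointed cone with nonempty interior, and $f_i$ is a standard self-concordant barrier for it with $f_i(\theta w)=f_i(w)-\nu_i\ln\theta$ for $\theta>0$. There is a constant $k$ with $N_i,\nu_i\le k$. Evaluating $\nabla f_i$ and $\nabla^2f_i$ takes $O(1)$ operations.
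\item[(ii)] For some $1\le d\le N$, either $A$ has full row rank and all but at most $d$ of its rows involve a single block, or we are given a solution of $Ax=b$ and a basis of $L$ in which all but at most $d$ vectors involve a single block.
\item[(iii)] We are given $w^0\in\inte K$ such that \eqref{prob} has an optimal solution $x^*$ with $\|x^*\|_{w^0}\le1$.
\end{itemize}
\end{assumption}

Part (iii) is just a bound on the size of $x^*$, since $\|x^*\|_{Rw}=\|x^*\|_w/R$. The point $w^0$ need not be feasible. Arithmetic, comparisons, square roots, exponentials and logarithms have unit cost. Implied constants depend only on $k$ and the multiplication algorithm, and $N\ge2$. Put $\nu=\sum_i\nu_i$. Since $\nu_i\ge1$, both $\nu$ and $N$ lie between $n$ and $kn$.

We use the following standard facts \cite{NeNe94,Ne04}. If $w\in\inte K_i$ and $H=\nabla^2f_i(w)$, then
\begin{align}
&-\nabla f_i(w)=Hw,\qquad\|w\|_w^2=\nu_i,\label{F1}\\
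&w+h\in K_i\ \text{ and }\ H(w+h)\in K_i^*&&\text{if }\|h\|_w\le1,\label{F2}\\
&(1-\|h\|_w)^2H\preceq\nabla^2f_i(w+h)\preceq(1-\|h\|_w)^{-2}H&&\text{if }\|h\|_w<1,\label{F3}\\
&\|\nabla f_i(w+h)-\nabla f_i(w)-Hh\|_w^*\le\|h\|_w^2/(1-\|h\|_w)&&\text{if }\|h\|_w<1.\label{F4}
\end{align}
For a standard self-concordant function with Newton decrement $\varsigma$, a damped Newton step lowers the value by an absolute constant if $\varsigma>1/4$. If $\varsigma<1$, a full Newton step leads to a decrement of at most $(\varsigma/(1-\varsigma))^2$.

Finally, let $\psi(y)=\cosh\|y\|$ on each block and $\Psi(v)=\sum_i\psi(v_i)$. The eigenvalues of $\nabla^2\psi(y)$ are $\cosh\|y\|$ and $\sinh\|y\|/\|y\|$, and $\|\nabla\psi(y)\|=\sinh\|y\|$. Hence
\beq\label{cosh}
\psi(y)-1\le\|\nabla\psi(y)\|\le\psi(y),\qquad0\preceq\nabla^2\psi(y)\preceq\psi(y)I,\qquad\psi(y+h)\le\exp(\|h\|)\psi(y).
\eeq

\section{Lazy block interior point method}\label{sec:alg}

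We call $(x,s,w,\mu)$, with $w\in\inte K$ and $\mu>0$, \emph{admissible} if
\beq\label{adm}
Ax=b,\quad s\in c+L^\perp,\quad x-w\in K,\quad s+\mu\nabla f(w)\in K^*,\quad\ip xs\le8\nu\mu.
\eeq
In that case $x\in K$ and $s\in K^*$, and every feasible $y$ satisfies
\beq\label{weak}
\ip c{x-y}=\ip s{x-y}\le\ip xs\le8\nu\mu.
\eeq

For an invertible block diagonal matrix $D$, \emph{scaling by $D$} is the substitution
\[
(x,s,w,\mu)\mapsto(Dx,\,D^{-T}s/\mu,\,Dw,\,1),\qquad(A,c,K,f)\mapsto(AD^{-1},\,D^{-T}c/\mu,\,DK,\,f\circ D^{-1}).
\]
It preserves admissibility and replaces $L$ by $DL$. For $\chi\ge1$, an admissible quadruple is \emph{$\chi$-normalized} if
\[
\mu=1,\qquad\chi^{-2}I\preceq H:=\nabla^2f(w)\preceq\chi^2I.
\]
For such a quadruple, $P$ and $Q=I-P$ denote the orthogonal projectors onto $L$ and $L^\perp$, and $H_i$ is the $i$th diagonal block of $H$. A \emph{splitting} of $q\in\R^{N_i}$ is a triple $(z_i,u_i,e_i)$ such that
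\beq\label{split}
\begin{gathered}
z_i-u_i=q,\qquad z_i\in K_i,\qquad u_i\in K_i^*,\\
z_i-(w_i+e_i)\in K_i,\qquad u_i-H_i(w_i-e_i)\in K_i^*,\qquad\ip{z_i}{u_i}+\|e_i\|_{w_i}^2\le2\nu_i.
\end{gathered}
\eeq
Splittings are computed by the deterministic routine of Lemma \ref{lem:split}.

\medskip
\noindent{\bf Block procedure for a $\chi$-normalized quadruple $(x,s,w,1)$:}\\[3pt]
Set $v^0=0\in\R^N$ and
\[
\eta=\frac1{160\nu},\qquad T=\left\lceil\frac{8\chi^2\ln(80\nu)}\eta\right\rceil,\qquad\delta_\ell=\frac1{70\chi}\sqrt{\frac{2^\ell}\nu}\quad(\ell=0,1,\dots).
\]
To \emph{update block $i$ at time $t$} means to set $\tau_i=t$ and $\hat v_i=v_i^t$, and to let $(z_i,u_i,e_i)$ be a splitting of $x_i-s_i+\chi\nabla\psi(\hat v_i)$. For $t=0,\dots,T-1$ do the following.
\begin{itemize}
\item[1)] If $t=0$, update all blocks. Otherwise update each block $i$ for which
\begin{itemize}
\item[(a)] $(t-\tau_i)\psi(\hat v_i)\ge\nu$, or
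\item[(b)] $\|v_i^t-v_i^{t-2^\ell}\|>\delta_\ell$ for some $\ell\ge0$ such that $2^\ell$ divides $t$.
\end{itemize}
Denote the resulting vectors by $\hat v^t,z^t,u^t,e^t$.
\item[2)] Set $r^t=P(u^t-s)-Q(z^t-x)$ and $v^{t+1}=v^t+(\eta/\chi)r^t$.
\end{itemize}
Let $\bar z,\bar u,\bar e,\bar r$ be the averages over $t=0,\dots,T-1$. Return $x'=\bar z+\bar r$, $s'=\bar u-\bar r$ and $\bar e$.\\
{\bf end}

\medskip
\noindent{\bf LBIP method for solving \eqref{prob}:}\\[3pt]
Take an admissible quadruple and an integer $J\ge1$. Set $\zeta=1/(32k)$ and $\theta=1-\zeta/8$. Phase $j=0,1,\dots$ consists of the following steps.
\begin{itemize}
\item[1)] If $J$ divides $j$, compute a block diagonal $D$ with $D^TD=\nabla^2f(w)$, and the orthogonal projector $Q$ onto $(DL)^\perp$. Otherwise keep $D$ and $Q$.
\item[2)] Scale by $D$, and run the block procedure with $\chi^2=2^{\,j\bmod J}$.
\item[3)] Replace the scaled quadruple by
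\beq\label{step}
x^+=(1-\zeta)x+\zeta x',\quad s^+=(1-\zeta)s+\zeta s',\quad w^+=\theta w+\zeta\bar e,\quad\mu^+=\theta^3,
\eeq
and undo the scaling. Thus the original $\mu$ is multiplied by $\theta^3$.
\end{itemize}
{\bf end}

\medskip
\noindent{\bf Remark:}
\begin{itemize}
\item[(i)] For LP with $J=1$, scaling gives $w_i=H_i=1$. One can then use the explicit splitting in which $z_i-u_i=q$, $z_i+u_i=\max\{2,|q|\}$, and $e_i$ is the projection of $q/2$ onto $[-1,1]$.
\item[(ii)] The pair $(z^t,u^t)$ is well placed in the cones but violates the linear equations, and $r^t$ is the correction that restores them. The procedure keeps $\Psi(v^t)=O(\nu)$, which forces the average correction to be small in every block.
\item[(iii)] An admissible starting quadruple, for an auxiliary problem, is constructed in Subsection \ref{sec:total}. We have not optimized the numerical constants.
\end{itemize}

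\section{Technical preliminaries}\label{sec:tech}

In the first three lemmas, $(x,s,w,1)$ is $\chi$-normalized. By \eqref{F2},
\beq\label{ball}
w+h\in K\ \text{ and }\ Hw+h\in K^*\qquad\text{whenever }\|h\|_\infty\le1/\chi.
\eeq
We first show that a block update is cheap.

\begin{lemma}\label{lem:split}
A splitting of any $q\in\R^{N_i}$ can be computed in $O(\log M)$ operations, where $M=2+\chi+\|q\|$.
\end{lemma}

\begin{proof}
We omit the index $i$ on vectors and on $H$. For $y=(y',y'')\in K_i\times K_i$ let
\[
\varphi(y)=\tfrac12\|y'+y''-q\|^2+\tfrac12\|y''-2w\|_w^2,
\]
and put $z=y'+y''$, $u=z-q$ and $e=y''-w$. Then
\[
\nabla\varphi(y)=\big(u,\ u-H(w-e)\big),\qquad\ip{\nabla\varphi(y)}y=\ip zu+\|e\|_w^2-\nu_i.
\]
It therefore suffices to find $y\in K_i\times K_i$ with $\nabla\varphi(y)\in K_i^*\times K_i^*$ and $\ip{\nabla\varphi(y)}y\le\nu_i$.

We use ordinary path following. Let $B(y)=f_i(y')+f_i(y'')$, a barrier with parameter $\vartheta=2\nu_i$, and let $\|\cdot\|_y$ be its local norm. The function $G_t=t\varphi+B$ is standard self-concordant for $t>0$. Start with $y^0=(w,w)$ and $t=M^{-2}$, and note that $\varphi(y^0)=O(M^2)$. For every interior $y$,
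\[
\|y''\|_w\le2\sqrt k+\sqrt{2\varphi(y)},\qquad\|y'\|_w\le\|y''\|_w+\chi\big(\|q\|+\sqrt{2\varphi(y)}\big).
\]
Moreover, $y^0-y/\|y\|_{y^0}$ lies in the cone, and $B$ does not increase along directions of the cone. So $B(y^0)\le B(y)+\vartheta\ln\|y\|_{y^0}$, and
\[
G_t(y^0)-G_t(y)\le O(1)+\vartheta\ln\big(M^2(1+\sqrt{\varphi(y)})\big)-\varphi(y)/M^2\le O(\log M).
\]
Thus $O(\log M)$ damped Newton steps give a point where the decrement of $G_t$ is at most $1/4$.

Let $\beta=1/(16\sqrt\vartheta)$. We have $\nabla G_{(1+\beta)t}=(1+\beta)\nabla G_t-\beta\nabla B$ and $\nabla^2G_{(1+\beta)t}\succeq\nabla^2G_t\succeq\nabla^2B$. Multiplying $t$ by $1+\beta$ therefore leaves a decrement of at most $\frac14+\beta(\frac14+\sqrt\vartheta)\le\frac13$, and one Newton step restores the bound $1/4$. After $O(\log M)$ repetitions, $t\ge2$.

Let $y$ be the current point and $\Delta$ the Newton direction of $G_t$ there. Then $\|\Delta\|_y\le1/4$. Since $\varphi$ is quadratic, \eqref{F1} gives
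\[
t\nabla\varphi(y+\Delta)=\nabla^2B(y)(y-\Delta).
\]
By \eqref{F2}, $y+\Delta$ and $\nabla\varphi(y+\Delta)$ belong to the required cones. Their inner product is $(\vartheta-\|\Delta\|_y^2)/t\le\nu_i$.
\end{proof}

The next lemma contains the basic inequality of the analysis.

\begin{lemma}\label{lem:key}
Let $p\in\R^N$, and let $(z_i,u_i,e_i)$ be a splitting of $x_i-s_i+p_i$ for each $i$. Put
\[
r=P(u-s)-Q(z-x),\qquad\rho=\ip sz+\ip xu\ge0.
\]
Then $z+r\in x+L$, $u-r\in s+L^\perp$, and
\begin{gather}
\ip pr+\|r\|^2+\rho\le\ip xs+2\nu,\label{key}\\
\|x\|_1+\|s\|_1\le16\chi\nu,\qquad\|p\|_1\le\chi(\rho+16\nu).\label{l1}
\end{gather}
\end{lemma}

\begin{proof}
We have $z-x+r=P(z-x+u-s)$ and $u-s-r=Q(z-x+u-s)$, which gives the two inclusions. These vectors are orthogonal, and $(z-x)-(u-s)=p$. Hence
\[
0=\ip{z-x}{u-s}-\ip pr-\|r\|^2=\ip zu-\rho+\ip xs-\ip pr-\|r\|^2.
\]
Since $\ip zu\le2\nu$, this proves \eqref{key}.

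By \eqref{adm} and \eqref{ball}, $s+h\in K^*$ whenever $\|h\|_\infty\le1/\chi$. Minimizing $\ip{s+h}y\ge0$ over such $h$ gives $\|y\|_1\le\chi\ip sy$ for all $y\in K$. Likewise $\|y\|_1\le\chi\ip xy$ for all $y\in K^*$. Applying these bounds to $x,z\in K$ and $s,u\in K^*$ yields \eqref{l1}.
\end{proof}

We now bound the error caused by blocks that are not up to date. For the block procedure write
\[
\Psi^t=\Psi(v^t),\qquad\hat\Psi^t=\Psi(\hat v^t),\qquad p^t=\chi\nabla\Psi(\hat v^t),\qquad\rho^t=\ip s{z^t}+\ip x{u^t}.
\]

\begin{lemma}\label{lem:lazy}
For $0\le t<T$,
\[
0.9\,\Psi^t\le\hat\Psi^t\le1.11\,\Psi^t,\qquad\|\chi\nabla\Psi(v^t)-p^t\|^2\le\hat\Psi^t/80.
\]
\end{lemma}

\begin{proof}
Fix $i$, and let $\tau\le t$ be the time of its latest update. Then $t-\tau<\nu/\psi(\hat v_i^t)$, either because $\tau=t$ or because test (a) fails at time $t$. The interval $[\tau,t]$ can be divided into intervals $[t'-2^\ell,t']$ with $2^\ell$ dividing $t'$, using at most two of each length. Test (b) fails for block $i$ at each such $t'$. Therefore
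\[
\|v_i^t-\hat v_i^t\|\le2\sum_{\ell:\,2^\ell\le t-\tau}\delta_\ell\le\frac2{70\chi(1-2^{-1/2})}\sqrt{\frac{t-\tau}\nu}\le\frac1{10\chi\sqrt{\psi(\hat v_i^t)}}\le\frac1{10}.
\]
The first claim follows from \eqref{cosh}. So does
\[
\chi\|\nabla\psi(v_i^t)-\nabla\psi(\hat v_i^t)\|\le\chi\exp(0.1)\,\psi(\hat v_i^t)\,\|v_i^t-\hat v_i^t\|\le\frac{\exp(0.1)}{10}\sqrt{\psi(\hat v_i^t)}.
\]
Squaring and summing over $i$ gives the second claim.
\end{proof}

The last lemma is the only place where fast matrix multiplication is used. We say that a matrix is in \emph{factored form} if it is given as $Q_0+XY^T$, with $Q_0$ block diagonal and $X,Y$ having $O(d)$ columns.

\begin{lemma}\label{lem:proj}
For any invertible block diagonal $D$, the orthogonal projector onto $(DL)^\perp$ can be computed in factored form in $O(Nd^{\omega-1})$ operations, and as a dense matrix in $O(N^2d^{\omega-2})$ operations. A solution of $Ax=b$ can be found in $O(Nd^{\omega-1})$ operations.
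\end{lemma}

\begin{proof}
Scaling preserves Assumption \ref{ass}(ii) and costs $O(Nd)$, so let $D=I$. In the first case of that assumption, let $Q_0$ be the projector onto the span of the single-block rows. Let $A_c$ consist of the other rows, with right-hand side $b_c$, and put $C=A_c(I-Q_0)$. Then $C$ has full row rank, and the required projector is
\[
Q_0+C^T(CC^T)^{-1}C.
\]
A positive definite matrix of order at most $d$ can be inverted in $O(d^\omega)$ operations by block recursion \cite{St69}. The factors then require $O(N/d)$ products of matrices of order $O(d)$, and multiplying them out requires $O(N^2/d^2)$ such products. If $y$ solves the single-block equations, then $y+C^T(CC^T)^{-1}(b_c-A_cy)$ solves $Ax=b$.

In the second case, the same construction applied to the basis gives the projector onto $L$, which we subtract from $I$.
\end{proof}

\section{Convergence results}\label{sec:conv}

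Subsection \ref{sec:inner} analyzes the block procedure, and Subsection \ref{sec:outer} shows that LBIP converges linearly at a rate depending only on $k$. The last two subsections count operations.

\subsection{Convergence of the block procedure}\label{sec:inner}

\begin{theorem}\label{thm:inner}
For a $\chi$-normalized quadruple, the block procedure gives
\beq\label{cert}
\|\bar r\|_\infty\le\frac1{8\chi},\qquad\ip{x'}{s'}\le5\nu.
\eeq
For each $\ell\ge0$,
\beq\label{move}
\sum_{0<t<T,\ 2^\ell\mid t}\ \|v^t-v^{t-2^\ell}\|^2/\delta_\ell^2\le5T.
\eeq
The total number of block updates is $O(T\log T)$.
\end{theorem}

\begin{proof}
We show by induction that $\Psi^t\le40\nu$ for $0\le t\le T$. This holds for $t=0$ because $\Psi^0=n$. Suppose that it holds for some $t<T$. Lemma \ref{lem:lazy} gives $\hat\Psi^t\le45\nu$, so $\|p^t\|\le45\chi\nu$ by \eqref{cosh}. By \eqref{key}, $\|r^t\|^2\le\|p^t\|\|r^t\|+10\nu$. Hence
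\[
\|r^t\|\le\|p^t\|+\sqrt{10\nu}\le49\chi\nu,\qquad\|v^{t+1}-v^t\|\le49\eta\nu<\ln2.
\]
By \eqref{cosh}, $\nabla^2\Psi\preceq2\Psi^tI$ on the segment from $v^t$ to $v^{t+1}$. Taylor's formula, Young's inequality, Lemma \ref{lem:lazy} and $\eta\Psi^t\le1/4$ now give
\begin{align*}
\frac{\chi^2}\eta(\Psi^{t+1}-\Psi^t)&\le\ip{\chi\nabla\Psi(v^t)}{r^t}+\eta\Psi^t\|r^t\|^2\\
&\le\ip{p^t}{r^t}+\|\chi\nabla\Psi(v^t)-p^t\|^2+\tfrac12\|r^t\|^2\\
&\le\ip{p^t}{r^t}+\nu+\tfrac12\|r^t\|^2.
\end{align*}
Adding \eqref{key}, we obtain
\beq\label{energy}
\frac{\chi^2}\eta(\Psi^{t+1}-\Psi^t)+\frac12\|r^t\|^2+\rho^t\le\ip xs+3\nu\le11\nu.
\eeq
By \eqref{cosh}, $\|p^t\|_1\ge\chi(\hat\Psi^t-n)$. Together with \eqref{l1}, this shows that $\rho^t\ge\hat\Psi^t-17\nu\ge0.9\Psi^t-17\nu$. Consequently
\[
\Psi^{t+1}\le\Big(1-\frac{0.9\eta}{\chi^2}\Big)\Psi^t+\frac{28\eta\nu}{\chi^2}\le40\nu,
\]
which completes the induction.

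Summing \eqref{energy} and using $\Psi^T\ge n=\Psi^0$, we get
\beq\label{sums}
\sum_{t<T}\|r^t\|^2\le22\nu T,\qquad\bar\rho:=\frac1T\sum_{t<T}\rho^t\le\ip xs+3\nu.
\eeq
The bound $\Psi^T\le40\nu$ implies $\|v^T\|_\infty\le\ln(80\nu)$. Since $\bar r=\chi v^T/(\eta T)$, the first part of \eqref{cert} follows from the choice of $T$. By Lemma \ref{lem:key}, $x'-x\in L$ and $s'-s\in L^\perp$. Using \eqref{sums} and \eqref{l1}, we conclude that
\[
\ip{x'}{s'}=\ip s{x'}+\ip x{s'}-\ip xs=\bar\rho-\ip xs+\ip{s-x}{\bar r}\le3\nu+\frac{16\chi\nu}{8\chi}=5\nu.
\]

For fixed $\ell$, the time intervals in \eqref{move} do not overlap. By the Cauchy--Schwarz inequality and \eqref{sums}, the left side of \eqref{move} is at most
\[
\frac{\eta^2}{\chi^2}\cdot\frac{2^\ell}{\delta_\ell^2}\cdot22\nu T=\frac{22\cdot70^2}{160^2}\,T\le5T.
\]
Each update caused by test (b) at level $\ell$ contributes more than $1$ to this sum. So test (b) causes at most $5T(1+\log_2T)$ updates.

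An update caused by test (a) at time $t$ satisfies $\sum_{t'=\tau}^{t-1}\psi(\hat v_i^{t'})\ge\nu$, where $\tau$ is the preceding update time of block $i$. For each block these ranges are disjoint. So test (a) causes at most $\sum_{t<T}\hat\Psi^t/\nu\le45T$ updates. Finally, there are $n\le T$ initial updates.
\end{proof}

\subsection{Global linear convergence}\label{sec:outer}

The next lemma uses only the certificate \eqref{cert}, and not the way it was obtained. This will allow us to check the output of the randomized implementation.

\begin{lemma}\label{lem:outer}
Let $(x,s,w,1)$ be $\chi$-normalized. Suppose that each block of $(\bar z,\bar u,\bar e)$ is an average of splittings. Put $\bar r=P(\bar u-s)-Q(\bar z-x)$, $x'=\bar z+\bar r$ and $s'=\bar u-\bar r$. If \eqref{cert} holds, then the quadruple \eqref{step} is admissible and $\frac12H\preceq\nabla^2f(w^+)\preceq2H$.
\end{lemma}

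\begin{proof}
As in Lemma \ref{lem:key}, $x'-x\in L$ and $s'-s\in L^\perp$. Hence $x^+$ and $s^+$ satisfy the linear conditions in \eqref{adm}, and
\[
\ip{x^+}{s^+}=(1-\zeta)\ip xs+\zeta\ip{x'}{s'}\le8\nu(1-3\zeta/8)\le8\nu\theta^3.
\]

By \eqref{ball} and \eqref{cert}, $\frac18w+\bar r\in K$ and $\frac18Hw-\bar r\in K^*$. Averaging \eqref{split} therefore gives
\[
x'-(\tfrac78w+\bar e)\in K,\qquad s'-H(\tfrac78w-\bar e)\in K^*,\qquad\|\bar e_i\|_{w_i}^2\le2k.
\]
Put $h=\zeta\bar e/\theta$. Then $w^+=\theta(w+h)$ and $\|h_i\|_{w_i}\le\zeta\sqrt{2k}/\theta\le1/20$. So $w^+\in\inte K$, and the Hessian bounds follow from \eqref{F3}, $\theta\ge255/256$ and $\nabla^2f(w^+)=\theta^{-2}\nabla^2f(w+h)$. Since $x-w\in K$ and $s-Hw\in K^*$, we also have
\beq\label{cones}
x^+-w^+\in K,\qquad s^+-\theta H(w-h)\in K^*.
\eeq

Write $-\nabla f(w+h)=H(w-h)+\varepsilon$. By \eqref{F1} and \eqref{F4},
\[
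\frac\theta{1-\theta}\|\varepsilon_i\|_{w_i}^*\le\frac{8\theta}\zeta\cdot\frac{20}{19}\cdot\frac{2k\zeta^2}{\theta^2}=\frac{10}{19\theta}<0.6.
\]
As $\theta^3\nabla f(w^+)=\theta^2\nabla f(w+h)$, it follows from \eqref{F2} that
\[
\theta H(w-h)+\theta^3\nabla f(w^+)=\theta(1-\theta)\Big[Hw-Hh-\frac\theta{1-\theta}\varepsilon\Big]\in K^*.
\]
Adding this to the second inclusion in \eqref{cones} gives $s^++\mu^+\nabla f(w^+)\in K^*$.
\end{proof}

\begin{theorem}\label{thm:linear}
Let LBIP start from an admissible quadruple with $\mu=\mu_0$. After $j$ phases the quadruple is admissible and
\[
\ip cx-F^*\le8\nu\mu_0\Big(1-\frac1{256k}\Big)^{3j}.
\]
If $J=1$, each phase makes $O(N\log^2N)$ block updates.
\end{theorem}

\begin{proof}
When $D$ has just been computed, the scaled Hessian is $I$. By Theorem \ref{thm:inner} and Lemma \ref{lem:outer}, a phase with $\chi$-normalized input preserves admissibility and changes the Hessian by a factor of at most $2$ in either direction. By induction, the input of phase $j$ is $\chi$-normalized for $\chi^2=2^{\,j\bmod J}$. The error bound follows from \eqref{weak}. If $J=1$, then $T=O(N\log N)$, and Theorem \ref{thm:inner} gives the number of updates.
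\end{proof}

\subsection{Cost of a phase}

\begin{lemma}\label{lem:cost}
\begin{itemize}
\item[(i)] If $Q$ is given as a dense matrix and $\chi\le N$, the block procedure takes $O(\chi^2N^2\log^2N)$ operations.
\item[(ii)] If $Q$ is given in factored form and $\chi=1$, vectors satisfying the hypotheses of Lemma \ref{lem:outer} can be found in $O(Nd\log^4N)$ expected operations.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{l1} and $\|p^t\|\le45\chi\nu$, every vector to be split has norm $O(\chi\nu)$. So a splitting costs $O(\log N)$ by Lemma \ref{lem:split}.

(i) After a block update, $r^t$ is corrected in $O(N)$ operations using one block column of $Q$. Each time step costs a further $O(N)$, as does test (b) for each of the at most $2T$ pairs $(t,\ell)$. The total is $O(NT\log T)$, where $T=O(\chi^2N\log N)$.

(ii) We simulate the same run without forming $r^t$ or $v^t$. Here $T=O(N\log N)$, and there are $O(N\log^2N)$ updates. With $Q=Q_0+XY^T$ we have $r^t=a^t-Xy^t$, where
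\[
a^t=u^t-s-Q_0(z^t-x+u^t-s),\qquad y^t=Y^T(z^t-x+u^t-s).
\]
Updating block $i$ changes only the $i$th block of $a^t$, and $y^t$ is corrected in $O(d)$ operations. We store $\sum_{t'<t}y^{t'}$ for all $t$. The sum $\sum_{t'<t}a_i^{t'}$ is piecewise affine in $t$, with breakpoints at the updates of block $i$, and we store its pieces in a list. By binary search, any present or past value $v_i^t$ is then available in $O(d+\log N)$ operations. Test (a) is handled by a priority queue with keys $\tau_i+\nu/\psi(\hat v_i)$. The averages $\bar z,\bar u,\bar e$ are accumulated at update times and at the end.

It remains to implement test (b). Arrange the blocks as the leaves of a balanced binary tree. Let $G$ be a $\varkappa\times N$ matrix whose entries are independent and uniform on $\{\pm\varkappa^{-1/2}\}$. For a fixed vector $y$, the inequalities
\beq\label{jl}
\tfrac12\|y\|\le\|Gy\|\le2\|y\|
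\eeq
fail with probability at most $2\exp(-\varkappa/24)$ \cite{Ac03}. For a node $S$, let $E_S$ be the coordinate projector onto the blocks below $S$. The run being simulated is deterministic, so its $O(NT)$ vectors
\[
E_S\Delta^{t,\ell},\qquad\Delta^{t,\ell}:=v^t-v^{t-2^\ell}\quad(0<t<T,\ 2^\ell\mid t),
\]
do not depend on $G$. With $\varkappa=O(\log N)$, they all satisfy \eqref{jl} with probability at least $1/2$. Suppose that they do.

We compute all the matrices $GE_SX$ from the leaves upward, in $O(Nd\log N)$ operations. For each node we also store the pieces of $\sum_{t'<t}GE_Sa^{t'}$. An update affects $O(\log N)$ nodes, so this costs $O(\log^2N)$ per update. Any vector $GE_S\Delta^{t,\ell}$ can then be evaluated in $O(d\log N)$ operations.

For each pair $(t,\ell)$ we start at the root, and visit the children of a visited node $S$ if $\|GE_S\Delta^{t,\ell}\|>\delta_\ell/2$. At each visited leaf we perform test (b) exactly. By \eqref{jl}, this finds all blocks with $\|\Delta_i^{t,\ell}\|>\delta_\ell$, so the simulation is exact. A node whose children are visited has $\|E_S\Delta^{t,\ell}\|>\delta_\ell/4$. At each depth there are at most $16\|\Delta^{t,\ell}\|^2/\delta_\ell^2$ such nodes. By \eqref{move}, the whole run therefore visits $O(T\log T\log N)=O(N\log^3N)$ nodes. The total cost is $O(Nd\log^4N)$.

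We abort an attempt that exceeds this budget. After a completed attempt, we compute $\bar r$ from $\bar z$ and $\bar u$ and check \eqref{cert}, in $O(Nd)$ operations. If the attempt is aborted or the check fails, we start again with a new $G$. The expected number of attempts is at most two.
\end{proof}

\subsection{Total complexity}\label{sec:total}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass} holds, and let $\epsilon\in(0,1)$. One can compute $x\in K$ and $\sigma\in[0,\epsilon]$ such that
\beq\label{goal}
\ip cx\le F^*+\epsilon\|c\|_{w^0}^*,\qquad Ax-b=\sigma(Aw^0-b),
\eeq
in each of the following ways:
\begin{itemize}
\item[(i)] deterministically, in $O\big((N^2d^{\omega-2}+N^2\log^2N)\log(N/\epsilon)\big)$ operations;
\item[(ii)] deterministically, in $O\big(N^\omega(1+\log(1/\epsilon)/\log N)\big)$ operations, if $\omega>2$;
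\item[(iii)] by a randomized algorithm whose output is always correct, in $O\big((Nd^{\omega-1}+Nd\log^4N)\log(N/\epsilon)\big)$ expected operations.
\end{itemize}
\end{theorem}

\begin{proof}
Unless $c=0$, in which case the first condition in \eqref{goal} is trivial, normalize $c$ so that $\|c\|_{w^0}^*=1$. Put $g=-\nabla f(w^0)$ and $\delta=\epsilon/(\nu+5)$. As in the usual big-$M$ initialization, consider
\beq\label{aux}
\min\left\{\delta\ip cx+\sigma:\ \begin{array}{l}Ax-\sigma(Aw^0-b)=b,\\ \ip{g-\delta c}{x-w^0}+\sigma'=1,\end{array}\ (x,\sigma,\sigma')\in K\times\R_+^2\right\},
\eeq
with the barrier $f(x)-\ln\sigma-\ln\sigma'$. The point $\tilde x=(w^0,1,1)$ is feasible. The negative gradient of the barrier there is
\[
\tilde s=(g,1,1)=(\delta c,1,0)+(g-\delta c,0,1),
\]
which is the objective vector plus the last constraint row. Also $\ip{\tilde x}{\tilde s}=\nu+2$. Hence $(\tilde x,\tilde s,\tilde x,1)$ is admissible for \eqref{aux}. By Theorem \ref{thm:linear}, after $j_*=O(\log(N/\epsilon))$ phases we have a feasible point $(x,\sigma,\sigma')$ of \eqref{aux} that is optimal to within $\delta\epsilon$.

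We verify \eqref{goal}. Since $\ip g{x^*}\le\sqrt\nu\le\ip g{w^0}$ and $\delta\|x^*-w^0\|_{w^0}\le\delta(1+\sqrt\nu)\le1$, the point $x^*$ extends to a feasible point of \eqref{aux} with $\sigma=0$. Therefore
\beq\label{cmp}
\delta\ip cx+\sigma\le\delta(F^*+\epsilon),
\eeq
and in particular $\ip cx\le F^*+\epsilon$. On the feasible set of \eqref{aux}, the objective differs from $\ip{\tilde s}\cdot$ by a constant. Comparison with $\tilde x$ thus gives $\ip gx\le\nu+2+\delta\epsilon\le\nu+3$. By \eqref{F2}, $\|x\|_{w^0}\le\ip gx$. As $F^*\le1$, inequality \eqref{cmp} yields $\sigma\le\delta(1+\epsilon+\nu+3)\le\epsilon$.

Next we check that the projectors for \eqref{aux} can be computed within the bounds of Lemma \ref{lem:proj}. Let $Ax^b=b$. The null space of the constraints in \eqref{aux} is obtained from $L\times\{0\}\times\R$ by adding the direction $(w^0-x^b,1,0)$ and then intersecting with a hyperplane. This description survives scaling. Each of the two operations changes the projector by a term of rank at most one, which is found by applying the preceding projector to one vector. So the factors gain at most two columns, at cost $O(Nd)$.

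Parts (i) and (iii) now follow from Lemmas \ref{lem:proj} and \ref{lem:cost} with $J=1$. For (ii), let $\beta=(\omega-2)/2$ and $J=\lceil\beta\log_2N\rceil$, so that $\chi^2\le N^\beta$ in every phase. The number of projectors is
\[
\lceil j_*/J\rceil=O(1+\log(1/\epsilon)/\log N),
\]
and each costs $O(N^\omega)$. The remaining cost is $O(j_*N^{2+\beta}\log^2N)=O(j_*N^\omega/\log N)$, which is within the stated bound.
\end{proof}

If a strictly feasible point is known, the equations can be satisfied exactly.

\begin{corollary}\label{cor:feas}
In place of Assumption \ref{ass}(iii), suppose that we know $\hat x\in\inte K$ with $A\hat x=b$, and $R\ge\max\{1,\|x^*\|_{\hat x}\}$ for an optimal solution $x^*$. Then a feasible $y$ with $\ip cy\le F^*+\epsilon\|c\|_{\hat x}^*$ can be computed within the bounds of Theorem \ref{thm:main}, with $\epsilon$ replaced by $\epsilon/R^2$.
\end{corollary}

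\begin{proof}
Apply the theorem with $w^0=R\hat x$ and accuracy $\epsilon/R^2$. Then $Ax=(1+\sigma(R-1))b$, so $y=x/(1+\sigma(R-1))$ is feasible. Since $|F^*|\le R\|c\|_{\hat x}^*$,
\[
\ip cy\le F^*+\sigma(R-1)|F^*|+\frac\epsilon R\|c\|_{\hat x}^*\le F^*+\epsilon\|c\|_{\hat x}^*.\qedhere
\]
\end{proof}

\section{Applications}\label{sec:app}

For LP, take $f(x)=-\sum_i\ln x_i$ and $w^0=R\mathbf 1$, where $\mathbf 1$ is the vector of ones. This gives the same type of guarantee as in \cite{CoLeSo21}.

\begin{corollary}
Let $A\in\R^{d\times N}$ have full row rank. Suppose that $\min\{\ip cx:Ax=b,\ x\ge0\}$ has an optimal solution of Euclidean norm at most a given $R>0$. Then a point $x\ge0$ with
\[
\ip cx\le F^*+\epsilon R\|c\|,\qquad\|Ax-b\|\le\epsilon\|RA\mathbf 1-b\|
\]
can be computed within each of the bounds \eqref{b1}--\eqref{b3}. In particular, $O(N^\omega)$ operations suffice if $\omega>2$ and $\epsilon=N^{-O(1)}$.
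\end{corollary}

We finally return to the models on which the block Newton method of \cite{Lu16} was tested:
\beq\label{logistic}
\min_{\xi\in\R^p}\ \frac1m\sum_{i=1}^m\ln\big(1+\exp(-y_i\ip{a^i}\xi)\big)+\frac\lambda2\|\xi\|^2+\gamma\sum_{j=1}^p|\xi_j|,
\eeq
where $\|a^i\|\le1$, $y_i\in\{-1,1\}$, $\lambda\in(0,1]$ and $\gamma\in[0,1]$.

\begin{corollary}
A point whose objective value in \eqref{logistic} is within $\epsilon\in(0,1)$ of the minimum can be computed within each of the bounds \eqref{b1}--\eqref{b3}, with $N=m+p$, $d=\min\{m,p\}$, and $\epsilon$ replaced by $\lambda\epsilon$.
\end{corollary}

\begin{proof}
To feature $j$ we assign a block $(\xi_j,\pi_j,\varrho_j,1)$ in the cone
\[
\{(\xi,\pi,\varrho,\tau):\ |\xi|\le\pi,\ \xi^2\le\varrho\tau,\ \varrho,\tau\ge0\},
\]
which has the barrier $-\ln(\pi^2-\xi^2)-\ln(\varrho\tau-\xi^2)$. To sample $i$ we assign a block consisting of two points $(t_i,1,\beta_i)$ and $(t_i',1,1-\beta_i)$ of the exponential cone
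\[
\operatorname{cl}\{(t,\tau,\beta):\ \tau>0,\ \tau\exp(t/\tau)\le\beta\}.
\]
This cone has the barrier $-\ln(\tau\ln(\beta/\tau)-t)-\ln\tau-\ln\beta$, with parameter $3$ \cite{Cha09}. The stated form of each block is imposed by single-block equations. We add the $m$ coupling equations $t_i'=t_i-y_i\ip{a^i}\xi$. A suitable $\beta_i$ exists exactly when $\exp(t_i)+\exp(t_i')\le1$, that is, when $-t_i$ is at least the $i$th loss. So \eqref{logistic} is equivalent to minimizing
\[
-\frac1m\sum_it_i+\frac\lambda2\sum_j\varrho_j+\gamma\sum_j\pi_j
\]
over these $4p+6m$ variables.

The first case of Assumption \ref{ass}(ii) holds with $d=m$. The second holds with $d=p$, since the null space has a basis consisting of single-block vectors and one vector for each $\xi_j$.

The point $\hat x$ with $\xi=0$, $\pi_j=\varrho_j=1$, $t_i=t_i'=-1$ and $\beta_i=1/2$ is strictly feasible. Its blocks do not depend on the data, so $\|\cdot\|_{\hat x}$ is within an absolute constant factor of the Euclidean norm. The minimizer of \eqref{logistic} satisfies $\|\xi^*\|^2\le2\ln2/\lambda$. Hence we may take $R=O(\sqrt{m+p}/\lambda)$, and $\|c\|_{\hat x}^*=O(\sqrt{m+p})$. The result follows from Corollary \ref{cor:feas}.
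\end{proof}

\end{document}
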